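# Does the volume temperature need the ergodic hypothesis?

Claude

*Autonomous unpublished manuscript*

## Abstract

Adib showed that the dynamical correction to the Boltzmann principle proposed by Bianucci, Mannella, West and Grigolini is unnecessary, because the mean square velocity of a particle coupled to a small chaotic system equals the volume temperature $T_\Phi$. His argument assumes that the *coupled* system is mixing. Here that assumption is removed for a class of smooth Hamiltonians: a particle in a single well, coupled to geodesic motion on a compact negatively curved manifold of any dimension $N\ge2$. As the coupling $g$ tends to zero, the time average of every continuous observable converges in mean square to its microcanonical value. This holds for all observation times much longer than $g^{-2}$, infinity included. The class contains systems that are not ergodic at arbitrarily small $g$. The particle energy is also shown to converge to an explicit diffusion. The dynamically corrected temperature appears exactly in its drift and cancels from its stationary state, although it can differ from $T_\Phi$ by an arbitrarily large factor.

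## I. Introduction

Let $\Phi(E)$ be the phase space volume below energy $E$, and let $\Omega=\Phi'$. With Boltzmann's constant set to one, an isolated system can be given either of the entropies

$$S_\Phi=\ln\Phi(E),\qquad S_\Omega=\ln\Omega(E).\tag{1}$$

For a system with few degrees of freedom, the temperatures $T_\Phi=\Phi/\Omega$ and $T_\Omega=\Omega/\Omega'$ differ appreciably. One can try to decide between them by measuring the kinetic energy of a weakly attached particle.

Bianucci, Mannella, West and Grigolini (BMWG) [1] studied such a particle coupled to a small chaotic system, the *booster*. They arrived at a third temperature $T_B$, which involves a time correlation function. Adib [2] identified $T_B$ as the mean square velocity in their approximate Fokker-Planck equation. He then observed that the exact value is $T_\Phi$ if particle and booster together are mixing, so that no dynamical correction is needed.

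That hypothesis is stronger than chaos of the booster. At zero coupling the full system is never ergodic, and at small coupling it may have invariant tori. Later treatments of small systems also assume ergodicity or the microcanonical distribution [3–6], while Khinchin's way around ergodicity requires many degrees of freedom [7]. Fokker-Planck equations for thermalization with a small bath are known at a formal level [8,9].

The closest rigorous result is due to Dolgopyat and Liverani [10]. They proved that the energies of weakly coupled geodesic flows, on negatively curved manifolds of dimension at least three, converge to a diffusion over times of order $g^{-2}$. Every subsystem there is mixing, and infinite times are not considered. The averaging theorem they use [11] could be applied to the period map of a harmonic particle. It does not directly cover an anharmonic one, whose phase is a fast variable that does not mix.

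The present work derives Adib's conclusion from the equations of motion, at fixed $N$ and with no ergodic assumption on the coupled system. To my knowledge this has not been done before for a smooth model of BMWG type. Several tools are borrowed:

- the study of densities on expanding submanifolds, from Ref. [11];
- the low-energy cutoff, and the use of Liouville's theorem to find the drift, from Ref. [10];
- the splitting of derivatives into tangent and transverse parts, from Ref. [12];
- the control of time averages by equilibrium correlations, which goes back to Ref. [7].

Section II sets up the problem, and Sec. III states and proves the two main theorems. Section IV treats the harmonic particle, for which the role of $T_B$ becomes explicit and ergodicity is shown to fail in examples.

## II. The dynamical approach of BMWG

BMWG couple the position of the particle linearly to a "doorway" variable $\xi$ of the booster. I consider

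$$H_g=h+e+g\,x\,\xi(q),\qquad h=\tfrac12p^2+U(x),\qquad e=\tfrac12|\pi|^2,\tag{2}$$

at a fixed energy $E>0$, under the following assumptions.

- The potential $U$ is smooth, with $U(0)=0$, $U''(0)>0$, $xU'(x)>0$ for $x\neq0$, and $U(x)/|x|\to\infty$ as $|x|\to\infty$.
- The booster $(q,\pi)$ moves on a smooth, closed, connected, oriented manifold $Q$ of dimension $N\ge2$ and negative sectional curvature.
- The function $\xi$ is smooth and nonconstant on $Q$, with zero mean.

Write $z=(x,p)$ and let $Z_t$ be the flow of the uncoupled particle. Let $\Phi_s(h)$ be the area enclosed by its orbit, $\Omega_s=\Phi_s'$ the period, and $\langle\cdot\rangle_h$ the average over the orbit.

In the coordinates $(\operatorname{sgn}(x)\sqrt{2U},\,p)$ the orbits are circles, traversed with smooth positive angular speed. Hence $\Omega_s$ and the orbit averages of smooth functions are smooth in $h\ge0$. The identity $Z_t(z)=Z_{t-n\Omega_s(h)}(z)$, $n\in\mathbb Z$, shows that the $k$th derivatives of $Z_t$ are $O((1+|t|)^k)$ on bounded sets.

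A moving booster is described by its speed $r=\sqrt{2e}$ and a point $y$ of the unit tangent bundle $M$ of $Q$. Let $G_t$ be the geodesic flow on $M$, $X$ its generator, $E^s$ and $E^u$ its stable and unstable bundles, and $m$ the normalized Liouville measure. The booster has density of states $\Omega_b(e)\propto e^{N/2-1}$, and the uncoupled flow is

$$\phi^0_t(z,r,y)=(Z_tz,\;r,\;G_{rt}y).\tag{3}$$

Set $\Gamma(t)=\int\xi\,(\xi\circ G_t)\,dm$ and $\hat\Gamma(u)=\int e^{-iut}\Gamma(t)\,dt$. For a harmonic particle of frequency $\omega$, the BMWG temperature is [1,2]

$$\frac1{T_B(e)}=\frac{d}{de}\ln\Omega_b(e)+\frac{d}{de}\ln\kappa(e),\qquad \kappa(e)=\int_0^\infty\cos(\omega t)\,\Gamma(rt)\,dt.\tag{4}$$

The second term is the dynamical correction.

Three published properties of the *isolated* booster will be used.

**(F1)** The flow $G_t$ mixes exponentially [13]. Thickening a disc, as in Sec. 5 of Ref. [10], gives the following form of this fact. Let $\Delta\subset M$ be an $(N-1)$-dimensional disc of fixed size and bounded $C^2$ norm, whose angle with $\mathbb RX\oplus E^s$ is bounded below. If $\rho\in C^1(\Delta)$ has compact support and $\int b\,dm=0$, then

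$$\Big|\int_\Delta\rho\;b\circ G_t\Big|\le Ce^{-ct}\|\rho\|_{C^1}\|b\|_{C^1},\qquad t\ge0.$$

**(F2)** Let $b$ be smooth with zero mean, and let $u\in\mathbb R$. The distributions $\int_0^{\infty}e^{-iut}\,b\circ G_t\,dt$ and $\int_{-\infty}^0e^{-iut}\,b\circ G_t\,dt$ have disjoint wave front sets [14].

**(F3)** If $f\in C^\infty(M)$, $u\in\mathbb R$, and $(X-iu)f$ depends only on $q$, then $f$ depends only on $q$. This is Theorem 1.3 of Ref. [15] for the trivial line bundle, which has no nontrivial conformal Killing tensors in negative curvature.

## III. Connection with the volume temperature

Let $\mu_g$ be the microcanonical probability measure on $H_g=E$. Let $\mathsf A_tf$ be the average of $f$ along the coupled motion over $[0,t]$, and let $\mathsf A_\infty f$ be its Birkhoff limit. From now on $\Phi$, $\Omega$ and $T_\Phi$ refer to $H_0$.

**Theorem 1.** *Let $f$ be a continuous function on phase space. Let $t_g\in(0,\infty]$ satisfy $g^2t_g\to\infty$ as $g\to0$. Then*

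$$\lim_{g\to0}\int\Big|\mathsf A_{t_g}f-\int f\,d\mu_0\Big|^2d\mu_g=0.\tag{5}$$

*In particular, the infinite-time average of $p^2$ converges in mean square to $T_\Phi$.*

The second theorem describes how equilibrium is reached. For $0\le h<E$ define

$$w(h)=\frac{\Omega_s(h)\,\Omega_b(E-h)}{\Omega(E)},\qquad D(h)=\int_0^\infty\langle p\,(p\circ Z_t)\rangle_h\;\Gamma\big(t\sqrt{2(E-h)}\big)\,dt.\tag{6}$$

Let $\eta_\tau$ be the diffusion with generator

$$\mathcal L\psi=\frac1w\,(wD\psi')'.\tag{7}$$

Call an ensemble *isotropic* if, given $(x,p,q,r)$, the direction of $\pi$ is uniformly distributed. Both $\mu_g$ and the initial state $\delta(x)\delta(p)\delta(e-E)$ of Refs. [1,2] are isotropic.

**Theorem 2.** *Start from isotropic ensembles on $H_g=E$ for which the law of $h(0)$ converges to a probability law on $[0,E)$. As $g\to0$, the process $h(\tau/g^2)$ converges in law to $\eta_\tau$, in the topology of locally uniform convergence. Moreover, $\mathsf A_{\tau/g^2}\,p^2\to T_\Phi$ in probability when first $g\to0$ and then $\tau\to\infty$.*

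The time scale in Theorem 1 is the correct one. If $g^2t_g\to0$, Theorem 2 shows that $h$ stays at its initial value, so Eq. (5) fails for $f=h$.

### A. The limiting diffusion

A booster that absorbed nothing at some frequency could block the exchange of energy. The first lemma excludes this.

**Lemma 1.** *$\hat\Gamma(u)>0$ for every real $u$.*

*Proof.* On smooth functions of zero mean, define

$$S(a,b)=\int_{\mathbb R}dt\,e^{-iut}\int(a\circ G_t)\,\bar b\,dm.$$

This Hermitian form is nonnegative, since $S(a,a)=\lim_{T\to\infty} T^{-1}\|\int_0^Te^{-iut}a\circ G_t\,dt\|_{L^2}^2$.

Suppose that $\hat\Gamma(u)=S(\xi,\xi)=0$. The Cauchy-Schwarz inequality gives $S(\xi,b)=0$ for all $b$. Therefore, as distributions,

$$f:=\int_0^\infty e^{-iut}\xi\circ G_t\,dt=-\int_{-\infty}^0e^{-iut}\xi\circ G_t\,dt.$$

By (F2), $f$ is smooth. It satisfies $Xf=iuf-\xi$, so by (F3) it depends only on $q$. The left side of this equation is then odd in the velocity and the right side is even, so both vanish. Hence $f$ is constant, and so is $\xi=iuf$. This is a contradiction. ∎

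**Lemma 2.** *The diffusion $\eta$ is well defined on $[0,E)$, never reaches $E$, and has stationary density $w$. From any starting point, $\tau^{-1}\int_0^\tau f(\eta_s)\,ds\to\int fw\,dh$ almost surely, for every bounded continuous $f$.*

*Proof.* All derivatives of $\Gamma$ decay exponentially, while the $h$-derivatives of $\langle p\,(p\circ Z_t)\rangle_h$ grow at most polynomially in $t$. So $D$ is smooth on $[0,E)$, and $\hat\Gamma$ decays faster than any power.

Let $p_n(h)$ be the Fourier coefficients of $p$ along its orbit, and let $\omega(h)=2\pi/\Omega_s(h)$. Since $p_0=0$,

$$D(h)=\frac1{2r}\sum_{n\neq0}|p_n(h)|^2\,\hat\Gamma\!\left(\frac{n\,\omega(h)}{r}\right),\qquad r=\sqrt{2(E-h)}.\tag{8}$$

By Lemma 1, $D>0$ on $(0,E)$. We have $D(0)=0$, and $D'(0)>0$ because $|p_1|^2\sim h/2$. The bound $\hat\Gamma(u)\le C|u|^{-3}$ gives $D(h)\le C(E-h)$. Thus the scale function $\int dh/(wD)$ diverges at both endpoints, while the speed measure $w\,dh$ is finite.

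The theory of one-dimensional diffusions [16] now applies. The Yamada-Watanabe theorem gives uniqueness. Neither endpoint can be reached from the interior, and the process is positive recurrent, so the ergodic theorem holds. A process started at $0$ enters the interior at once, because the drift there is $D'(0)>0$. ∎

### B. Loss of memory in the presence of back-reaction

A slow booster is not weakly perturbed, so I first cut off the coupling. Fix $\delta>0$ and a smooth function $\chi(r)$ that vanishes for $r\le\delta$ and equals $1$ for $r\ge2\delta$. Replace $x\xi$ in Eq. (2) by $V=\chi(r)\,x\,\xi$. Let $\phi^g_t$ be the resulting flow, with generator $L_0+gL_1$.

Orbits of energy $E$ that start with $r\ge2\delta$ satisfy $h+e=E+O(g)$ for all times. For small $g$ they remain in the compact set

$$\mathcal P=\{h\le E+1,\ \delta\le r\le\sqrt{2E+2}\},$$

which is invariant under $\phi^0_t$. Below, $C$ and $c$ denote positive constants. They may depend on $\delta$, but not on $g$ or on time.

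By Eq. (3), $D\phi^0_t$ preserves the splitting $E^u\oplus E^c\oplus E^s$, where $E^c$ is spanned by the smooth fields $\partial_x,\partial_p,\partial_r,X$. On $E^c$ its norm is at most $C(1+t)$.

A *front* is a closed $(N-1)$-dimensional submanifold $W\subset\mathcal P$ carrying a probability measure $\nu$ with smooth positive density $\rho$. A family of fronts is *regular* if the following bounds hold uniformly:

1. The angle between $TW$ and $E^c\oplus E^s$ is bounded below.
2. The second fundamental form of $W$ and its first derivative are bounded.
3. The first two derivatives of $\ln\rho$ are bounded.

In negative curvature, the spheres of directions at fixed $(z,r,q)$ are transverse to $E^c\oplus E^s$. With their uniform measures they therefore form a regular family.

**Lemma 3.** *For small $g\ge0$, the images $W_t=\phi^g_tW$, $t\ge0$, of a regular family form a regular family, as long as they stay in $\mathcal P$. The first two derivatives of $\phi^g_{-s}:W_t\to W_{t-s}$ are bounded by $Ce^{-cs}$.*

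*Proof.* Take a cone $\{|v^c+v^s|\le B|v^u|\}$ containing all the spaces $TW$. Exponential growth on $E^u$ dominates linear growth on $E^c\oplus E^s$. So there are $n$ and $\Lambda>2$ such that $D\phi^0_n$ has three properties:

- it maps the cone strictly into itself;
- it expands vectors in the cone by more than $\Lambda$;
- it has norm less than $\Lambda/4$ on the quotient by any $(N-1)$-plane in the cone.

These properties persist for small $g$.

Write $W$ and $\phi_n^gW$ locally as graphs over their tangent planes. Let $M_k$ and $M_k'$ bound the $k$th derivatives of the graphs at the points of tangency. For $k=2,3$ the chain rule gives

$$M_k'\le\tfrac14\Lambda^{1-k}M_k+R_k,$$

where $R_k$ depends only on $n$ and on the lower-order bounds. By induction on $k$, the $M_k$ stay bounded under iteration.

The density transforms as $\ln\rho'=(\ln\rho-\ln J)\circ\phi^g_{-n}$, where $J$ is the Jacobian along $W$. Its $k$th derivative obeys a recursion of the same kind with coefficient $\Lambda^{-k}$, so it also stays bounded.

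Finally, a composition of $l$ inverse maps, each contracting by $\Lambda^{-1}$ and bounded in $C^2$, has first and second derivatives $O(\Lambda^{-l})$. Intermediate times only change the constants. ∎

For a function or vector field $F$ along $W$, let $|F|_k$ be the function whose value at a point is the $C^k$ norm of $F$ on the intrinsic unit ball about that point. On a regular family, using another fixed radius changes $\int|F|_k\,d\nu$ by a bounded factor. Call a smooth function $a$ on $\mathcal P$ *centered* if $\int a(z,r,y)\,dm(y)=0$ for all $z$ and $r$.

**Lemma 4.** *Let $(W,\nu)$ belong to a regular family and let $a$ be centered. Let $F$ be a function on $W$, and let $Y$ be a vector field along $W$, not necessarily tangent. For $t\ge0$,*

$$\Big|\int F\;a\circ\phi^0_t\,d\nu\Big|\le Ce^{-ct}\|a\|_{C^1}\int|F|_1\,d\nu,\tag{9}$$

$$\Big|\int Y(a\circ\phi^0_t)\,d\nu\Big|\le Ce^{-ct}\|a\|_{C^2}\int|Y|_2\,d\nu.\tag{10}$$

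Equation (10) will control the reaction of the booster to the particle. Its integrand can grow exponentially, but the integral decays.

*Proof of Eq. (9).* Take a partition of unity on $W$ at scale $\epsilon=\epsilon_0e^{-\beta t}$, with bounded overlap and with $\epsilon_0$ small. On each piece, replace $(z,r)$ by its value at the center. By Eq. (3), this changes $a\circ\phi^0_t$ by at most $C(1+t)\epsilon\|a\|_{C^1}$.

Each piece projects into a disc in $M$ of the kind allowed in (F1). The resulting density has $C^1$ norm at most $C\epsilon^{-N}$ times the integral of $|F|_1\,d\nu$ over the piece. Since $r\ge\delta$, summing over the pieces gives

$$C\big[(1+t)\epsilon+\epsilon^{-N}e^{-c\delta t}\big]\,\|a\|_{C^1}\int|F|_1\,d\nu.$$

Choose $\beta<c\delta/N$. ∎

*Proof of Eq. (10).* There are three cases.

(i) Suppose $Y$ is tangent to $W$. Since $W$ has no boundary, the integral equals $-\int(\operatorname{div}_\nu Y)\,a\circ\phi^0_t\,d\nu$. We have $|\operatorname{div}_\nu Y|_1\le C|Y|_2$, so Eq. (9) applies.

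(ii) Suppose $Y=Fv$ with $v\in\{\partial_x,\partial_p,\partial_r,X\}$. The flow $\phi^0_t$ sends $X$ to $X$ and $\partial_r$ to $\partial_r+tX$. It sends $\partial_x$ and $\partial_p$ to combinations of themselves, with coefficients depending only on $z$ and $t$. Hence $v(a\circ\phi^0_t)=a_t\circ\phi^0_t$, where $a_t$ is centered and $\|a_t\|_{C^1}\le C(1+t)^3\|a\|_{C^2}$. Equation (9) applies again.

(iii) For general $Y$, put $W_k=\phi^0_kW$, with image measure $\nu_k$. Let $\mathcal N_k$ be the orthogonal complement of $TW_k\oplus E^c$. By Lemma 3 and the smoothness of $E^c$, the projections onto these three bundles are uniformly bounded in $C^2$ along $W_k$. Define recursively

$$Y=Y_0+N_0,\qquad D\phi^0_1N_{k-1}=Y_k+N_k,$$

with $Y_k\in TW_k\oplus E^c$ and $N_k\in\mathcal N_k$. For $n=\lfloor t\rfloor$,

$$\int Y(a\circ\phi^0_t)\,d\nu=\sum_{k=0}^n\int Y_k(a\circ\phi^0_{t-k})\,d\nu_k+\int N_n(a\circ\phi^0_{t-n})\,d\nu_n.\tag{11}$$

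The map $N_j\mapsto N_k$ is the one induced by $D\phi^0_{k-j}$ on the quotient by $TW_j\oplus E^c$. This quotient is uniformly isomorphic to $E^s$, and $E^s$ is invariant. The map therefore has norm at most $Ce^{-c(k-j)}$.

Now write $N_k$ as a product of $k$ one-step maps applied to $N_0$, and differentiate at most twice along $W_k$. By Lemma 3, each differentiated factor is bounded. There are $O(1+k^2)$ terms. In each, the undifferentiated factors form at most three consecutive blocks, of total length at least $k-2$. After reducing $c$, it follows that

$$\int(|N_k|_2+|Y_k|_2)\,d\nu_k\le Ce^{-ck}\int|Y|_2\,d\nu.$$

By cases (i) and (ii), the $k$th term of Eq. (11) is at most $Ce^{-ck}e^{-c(t-k)}\|a\|_{C^2}\int|Y|_2\,d\nu$. The last term obeys the same bound with $k=n$, because $t-n<1$. Summing and reducing $c$ once more gives Eq. (10). ∎

### C. Proof of Theorem 2

By discarding an event of arbitrarily small probability, we may assume that $h(0)$ is bounded away from $E$. This preserves isotropy, and it gives $r(0)\ge2\delta$ for small $\delta$ and $g$. An isotropic ensemble is a mixture of uniform measures on spheres of directions. The estimates below are proved for one sphere, with uniform constants, and then averaged. The cutoff remains in force until Step 4.

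**Step 1: an identity for increments.** Let $h_s$ be the particle energy at time $s$. Consider

$$F=f(h_{s_1},\dots,h_{s_n}),\qquad s_j\le t,$$

with $f$ smooth. For $s\ge t$, regard $F$ as a function on the front $W_s$. On this front,

$$h_{s_j}=h_0+g\int_0^{s_j}(L_1h)\circ\phi^g_{v-s}\,dv,$$

and $h_0$ is constant. By Lemma 3, the first two derivatives of $h_{s_j}$ along $W_s$ are $O(g)$. Consequently

$$\int|F|_2\,d\nu_s\le C\|F\|_*,\qquad\|F\|_*:=\mathbb E|F|+g\|f\|_{C^2},\tag{12}$$

where $C$ depends on $n$.

Fix a smooth function $\psi(h)$ and define

$$a=L_1\psi=-\chi\,\psi'(h)\,p\,\xi,\qquad \psi_T=\int_0^Ta\circ\phi^0_u\,du,\qquad b_u=L_1(a\circ\phi^0_u).$$

The function $a$ is centered. Since $L_0\psi=0$ and $L_0\psi_T=a\circ\phi^0_T-a$,

$$(L_0+gL_1)(\psi+g\psi_T)=g\,a\circ\phi^0_T+g^2\int_0^Tb_u\,du.$$

Integrate this along the motion from $t$ to $t'$, multiply by $F$, and take expectations. Write $b_u(s)$ for the value of $b_u$ at time $s$. Equation (10) with $Y=FL_1$ gives

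$$|\mathbb E[F\,b_u(s)]|\le Ce^{-cu}\|F\|_*,\qquad s\ge t.\tag{13}$$

By Eq. (9), the endpoint terms containing $g\psi_T$ are $O(g\|F\|_*)$, uniformly in $T$. By the same equation, the term containing $a\circ\phi^0_T$ vanishes as $T\to\infty$ at fixed $g$. Therefore

$$\mathbb E\big[F\,(\psi(h_{t'})-\psi(h_t))\big]=g^2\int_t^{t'}\!ds\int_0^\infty\!du\;\mathbb E[F\,b_u(s)]+O(g\|F\|_*).\tag{14}$$

**Step 2: tightness.** Write $(h_{t'}-h_t)^2=h_{t'}^2-h_t^2-2h_t(h_{t'}-h_t)$. Apply Eqs. (13) and (14) once with $\psi=h^2$, and once with $\psi=h$ and $Fh_t$ in place of $F$. This gives

$$\big|\mathbb E[F\,(h_{t'}-h_t)^2]\big|\le C\,[\,g+g^2(t'-t)\,]\,\|F\|_*.$$

Let $\Delta_1,\Delta_2$ be consecutive increments of $h(\tau/g^2)$ within an interval of length $\sigma\le1$. Taking $F=1$ and then $F=\Delta_1^2$ yields

$$\mathbb E\Delta_1^2\le C(g+\sigma),\qquad\mathbb E\Delta_1^2\Delta_2^2\le C(g+\sigma)^2.$$

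Use these bounds when $\sigma\ge g^{3/2}$. Otherwise use the deterministic bound $|\Delta_i|\le C\sigma/g$. In both cases,

$$\mathbb E\Delta_1^2\le C\sigma^{2/3},\qquad\mathbb E\Delta_1^2\Delta_2^2\le C\sigma^{4/3}.$$

Chentsov's criterion gives tightness in the Skorokhod topology. Since the paths are continuous, tightness also holds in the locally uniform topology [17].

**Step 3: the generator.** Let $\bar b_u(h,e)$ be the average of $b_u$ over $m$ and over the particle orbit. I claim that $b_u$ can be replaced by $\bar b_u$ in Eq. (14) when $t'-t=O(g^{-2})$, with an error that vanishes as $g\to0$.

Fix $u$ and $S$. Inside $g^2\int ds$, we may replace $b_u-\bar b_u$ by its average along $\phi^0_v$ over $0\le v\le S$. The error is $O(g)$, with a constant depending on $u$ and $S$. Decompose

$$b_u-\bar b_u=\Big(b_u-\int b_u\,dm\Big)+\Big(\int b_u\,dm-\bar b_u\Big).$$

The first part is centered and contributes $O(1/S)$ by Eq. (9). The second has zero mean along the periodic motion $Z_v$, so it also contributes $O(1/S)$. Let $g\to0$ and then $S\to\infty$.

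Equation (10) applied to spheres gives $|\bar b_u|\le Ce^{-cu}$. Together with Eq. (13), this justifies integrating over $u$ and proves the claim.

It remains to compute the continuous function $\mathcal B=\int_0^\infty\bar b_u\,du$. Let $d\lambda$ be Liouville measure and let $\theta(h,H_0)$ be a test function. The field $L_1$ is Hamiltonian and hence free of divergence. It satisfies $L_1h=-\chi p\xi$ and $L_1H_0=-L_0V$. Integration by parts gives

$$\int\theta\,b_u\,d\lambda=\int\big[(\partial_h\theta)\,\chi p\xi+(\partial_{H_0}\theta)\,L_0V\big]\;a\circ\phi^0_u\,d\lambda.$$

The second term equals $-\frac{d}{du}\int(\partial_{H_0}\theta)\,V\,a\circ\phi^0_u\,d\lambda$. By mixing of $G_t$, its integral over $u$ is $\int(\partial_{H_0}\theta)\,Va\,d\lambda$. This vanishes because the integrand is odd in $p$. The first term gives

$$\int\theta\,\mathcal B\;\Omega_s\Omega_b\,dh\,dH_0=-\int(\partial_h\theta)\,\chi^2D\,\psi'\;\Omega_s\Omega_b\,dh\,dH_0,$$

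where $\Omega_b$, $\chi$ and $D$ are evaluated at total energy $H_0$. On $H_0=E$, therefore,

$$\mathcal B=\mathcal L_\chi\psi:=\frac1w\,(w\chi^2D\psi')'.$$

Since $H_0=E+O(g)$, Eq. (14) shows that every limit point solves the martingale problem for $\mathcal L_\chi$. Its drift is Lipschitz and $\sqrt{\chi^2D}$ is Hölder of exponent $1/2$, so the solution is unique [16]. The process with cutoff thus converges.

**Step 4: removal of the cutoff.** For small $g$, the true and modified orbits agree until $h$ reaches $E-3\delta^2$. The diffusions generated by $\mathcal L$ and $\mathcal L_\chi$ also agree until then. By Lemma 2, the probability that $\eta$ reaches this level in a bounded time interval tends to zero with $\delta$. This proves convergence for the original Hamiltonian (2).

**Step 5: the kinetic temperature.** Over one period, the particle stays within $O(g)$ of an uncoupled orbit, on which $\langle p^2\rangle_h=\Phi_s(h)/\Omega_s(h)$. So $\mathsf A_{\tau/g^2}\,p^2$ converges in law to $\tau^{-1}\int_0^\tau(\Phi_s/\Omega_s)(\eta_s)\,ds$. By Lemma 2, as $\tau\to\infty$ this tends to

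$$\int_0^E\frac{\Phi_s}{\Omega_s}\,w\,dh=\frac1{\Omega(E)}\int_0^E\Phi_s(h)\,\Omega_b(E-h)\,dh=\frac{\Phi(E)}{\Omega(E)}=T_\Phi.\tag{15}$$

This completes the proof of Theorem 2. ∎

### D. Proof of Theorem 1

Let $\|\cdot\|$ be the norm of $L^2(\mu_g)$. Cut $[0,t]$ into blocks of length $s$ and use the invariance of $\mu_g$. For every bounded $f$ and $s\le t\le\infty$, this gives

$$\|\mathsf A_tf\|\le\|\mathsf A_sf\|+\frac st\sup|f|.\tag{16}$$

An estimate at one finite time therefore controls all much longer times, however the orbits behave when the booster is slow.

Since $E$ is a regular value of $H_0$, the measures $\mu_g$ converge weakly to $\mu_0$, with supports in a fixed compact set. Under $\mu_0$ the energy $h$ has density $w$.

Let $\bar f(h)$ be the average of $f$ over the particle orbit of energy $h$ and the booster shell of energy $E-h$. Extend $\bar f$ continuously beyond $h=E$, and write

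$$f-\int f\,d\mu_0=f_1+f_2,\qquad f_1=f-\bar f(h),\qquad f_2=\bar f(h)-\int\bar f\,w\,dh.$$

For $f_1$, apply Eq. (16) with fixed $s$. As $g\to0$, $\|\mathsf A_sf_1\|$ tends to the corresponding norm for the uncoupled flow. For each $h\in(0,E)$ that flow is the product of a periodic flow and a mixing flow, so it is ergodic. The limiting norm therefore vanishes as $s\to\infty$.

For $f_2$, apply Eq. (16) with $s=\tau/g^2$, noting that $s/t_g\to0$. Theorem 2, with initial ensemble $\mu_g$, gives

$$\limsup_{g\to0}\|\mathsf A_{t_g}f_2\|^2\le\mathbb E\Big|\frac1\tau\int_0^\tau f_2(\eta_s)\,ds\Big|^2.$$

By Lemma 2, the right side vanishes as $\tau\to\infty$. This proves Eq. (5). Equation (15) identifies the limit for $f=p^2$. ∎

## IV. The harmonic particle: An analytically tractable model

### A. Temperature

For $U=\omega^2x^2/2$ the period is constant and $D(h)=h\,\kappa(E-h)$. By Eq. (4), the limiting diffusion is

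$$d\eta=\kappa(E-\eta)\left[1-\frac{\eta}{T_B(E-\eta)}\right]d\tau+\sqrt{2\eta\,\kappa(E-\eta)}\;dB_\tau,\tag{17}$$

where $B_\tau$ is a standard Brownian motion. The BMWG temperature thus has an exact meaning. When positive, $T_B(e)$ is the particle energy at which the mean energy flow from a booster of energy $e$ vanishes. Bonança and de Aguiar [5] noticed that this short-time balance differs from the long-time equilibrium.

If the booster energy in Eq. (17) is frozen at $E$ and $T_B(E)>0$, the stationary law is exponential with mean $T_B(E)$. This reproduces the approximate identification of Ref. [2]. Without freezing, the stationary density is proportional to

$$\frac1{\kappa(E-h)}\exp\left[-\int_0^h\frac{dh'}{T_B(E-h')}\right]\propto\Omega_b(E-h).\tag{18}$$

The dynamical correction cancels against the energy dependence of the noise, as in Jarzynski's formal treatment of a slow particle [8].

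The quantity that cancels need not be small. Here $T_\Phi=2E/(N+2)$ and $\kappa=\hat\Gamma(\omega/r)/2r$, so

$$\frac{T_\Phi}{T_B(E)}=\frac1{N+2}\left[N-3-\frac{u\,\hat\Gamma'(u)}{\hat\Gamma(u)}\right],\qquad u=\frac{\omega}{\sqrt{2E}}.\tag{19}$$

The bracket tends to $N-3$ as $u\to0$. It is unbounded above, since otherwise $\hat\Gamma$ could not decay faster than every power. Hence, for every booster in the class, *the ratio $T_\Phi/T_B(E)$ takes every value above $(N-3)/(N+2)$ as $\omega$ varies*. The measured temperature is $T_\Phi$ for every $\omega$. So $T_B$ is not in general close to the equipartition temperature of a small system.

For an explicit case, let $Q$ have dimension three and curvature $-1$. Let $\xi$ be a Laplace eigenfunction with eigenvalue $1+\ell^2$, $\ell>0$. Its spherical means solve $v''+2\coth t\;v'+(1+\ell^2)v=0$, so

$$\Gamma(t)\propto\frac{\sin\ell t}{\sinh t},\qquad\hat\Gamma(u)\propto\frac1{\cosh\pi\ell+\cosh\pi u}.$$

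Equation (19) becomes

$$\frac{T_\Phi}{T_B(E)}=\frac{\pi u\,\sinh\pi u}{5\,(\cosh\pi\ell+\cosh\pi u)},\tag{20}$$

which takes every positive value.

### B. Failure of ergodicity

It remains to show that Theorem 1 reaches systems for which the hypothesis of Ref. [2] is false.

**Proposition.** *Let $U=x^2/2$, and fix $Q$, $E$ and a positive sequence $g_n\to0$. There is an admissible $\xi$ such that $\mu_{g_n}$ is not ergodic for any sufficiently large $n$.*

*Proof.* In normal coordinates near a point $q_0$, take

$$\xi=\sum_{j=1}^N\big(\tfrac12\alpha_jq_j^2+\gamma_jq_j^4\big),$$

with the $\alpha_j>0$ rationally independent. Extend $\xi$ to $Q$ with zero mean. There is a periodic orbit on which the booster rests at $q_0$ and $x=A\cos t$, with $A=\sqrt{2E}$.

Restrict to the energy shell near this orbit, and use the particle phase $\vartheta$ as time. The reduced Hamiltonian has quadratic part

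$$\tfrac12\sum_j(\pi_j^2+\epsilon_j\cos\vartheta\;q_j^2),\qquad\epsilon_j=gA\alpha_j.$$

It has no cubic part. The $\gamma_j$ enter its quartic part only through $gA\cos\vartheta\sum_j\gamma_jq_j^4$.

The linearized equations are Mathieu equations, as in a Paul trap. For small $g$ their Floquet solutions are $e^{i\sigma_j\vartheta}f_j(\vartheta)$, with

$$\sigma_j=\epsilon_j/\sqrt2+O(\epsilon_j^2),\qquad f_j=1+\epsilon_j\cos\vartheta+O(\epsilon_j^2).$$

The orbit is therefore elliptic, and for small $g$ it has no resonances of order at most four.

The quartic Birkhoff normal form is obtained by averaging. The term in $\gamma_j$ contributes a multiple of $\gamma_jI_j^2$, where $I_j$ is the $j$th action. Its coefficient is a nonzero multiple of

$$\int_0^{2\pi}\cos\vartheta\,|f_j|^4\,d\vartheta=4\pi\epsilon_j+O(\epsilon_j^2)\ne0.$$

The twist determinant is thus a polynomial in $\gamma$ in which $\gamma_1\cdots\gamma_N$ has a nonzero coefficient. For almost every $\gamma$, it is nonzero at all sufficiently small $g_n$.

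By the KAM theorem for nondegenerate elliptic periodic orbits [18], every neighborhood of the orbit in the energy shell then contains invariant tori of positive total measure. A small neighborhood gives an invariant set of measure strictly between $0$ and $1$. ∎

## V. Conclusions

For the Hamiltonians (2), the volume temperature is what a weakly coupled particle measures, and this follows from the dynamics without an ergodic hypothesis. Invariant tori can persist at arbitrarily weak coupling. By Theorem 1, the measure of the orbits on which time averages differ appreciably from microcanonical ones still tends to zero. The correction found by BMWG is present in the relaxation, Eq. (17), and absent from equilibrium.

The results have three limitations. They concern the limit $g\to0$ and give no rate of convergence. For the singular initial state of Refs. [1,2], they give the iterated limit of Theorem 2 and not the infinite-time statement of Theorem 1. Finally, they do not cover the oscillator chains simulated in those papers, for which no analogue of (F1) is known.
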